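\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\F{\mathbb F}
\def\G{\Gamma}
\def\A{\mathcal A}
\def\x{\mathbf x}
\def\wh{\widehat}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\St{{\rm St}}
\def\sr{{\rm sr}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}

\begin{document}

\title[Semisimple profinite completions]{Finitely presented groups with semisimple profinite completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finitely presented, residually finite groups with property (T) whose profinite completions are infinite Cartesian products of finite simple groups. We deduce that no algorithm can decide whether two finitely presented, residually finite groups have a non-trivial finite quotient in common. If residual finiteness is not required, the simple factors can be prescribed by any sufficiently fast computation, and this gives a description of NP in terms of finite quotients.
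\end{abstract}

\maketitle

\section{Introduction}

The finite quotients of a group $\G$ are recorded by its profinite completion $\wh\G$. A profinite group is \emph{semisimple} if it is a Cartesian product of non-abelian finite simple groups. A \emph{frame} for a product of finite groups $\prod S_i$ is a finitely generated subgroup $\G$ that contains $\bigoplus S_i$ and is such that $\wh\G\to\prod S_i$ is an isomorphism. Thus a frame is a residually finite group whose finite quotients are known completely. Kassabov and Nikolov \cite{KN} proved that finitely generated semisimple groups have frames whenever the ranks of their factors tend to infinity. Decision problems, however, concern finite presentations, and one is led to ask: \emph{can a finitely presented, residually finite group have an infinite semisimple profinite completion?}

We shall show that it can. Fix integers $r\ge1$, $d\ge5$ and $b_1,\dots,b_r\ge2$. For $\x\in\N^r$ and $\mathbf k\in\{0,\dots,d-1\}^r$, put
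\[
b^{\x}=\prod_{c=1}^r b_c^{x_c},\qquad \beta_{\mathbf k}(\x)=\prod_{c=1}^r\binom{x_c+k_c}{k_c},\qquad \beta=\beta_{(d-1,\dots,d-1)}.
\]
A polynomial is \emph{admissible} if it has the form $\beta+\sum m_{\mathbf k}\beta_{\mathbf k}$ with $m_{\mathbf k}\in\N$.

\begin{thmA}\label{t:main}
Let $q$ be a prime power and let $F$ be admissible. For all sufficiently large $n$, the group
\[
\prod_{\x\in\N^r}\SL_{\,n\,b^{\x}F(\x)}(q)
\]
has a frame that is finitely presented and has property {\rm(T)}.
\end{thmA}

The factors are simple when $q=2$. In the smallest case they are the groups $\SL_{n2^j\binom{j+4}{4}}(2)$ with $j\ge0$.

Bridson and Wilton proved that one cannot decide whether a finitely presented group has a non-trivial finite quotient \cite{BW1}. They deduced that one cannot decide whether two finitely presented, residually finite groups have the same finite quotients \cite{BW2}. Their first question is decidable for residually finite groups, since it asks only whether the group is trivial. Theorem \ref{t:main} shows that its two-group version is not.

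\begin{thmA}\label{t:common}
There exist a finitely presented, residually finite group $\G$ and a recursive sequence of finite presentations for residually finite groups $\G_t$ such that:
\begin{enumerate}
\item all of these groups have property {\rm(T)} and semisimple profinite completions;
\item the set of $t\in\N$ for which $\G_t$ and $\G$ have a non-trivial finite quotient in common is recursively enumerable but not recursive.
\end{enumerate}
\end{thmA}

The groups in these theorems are Steinberg groups over rings obtained from the following result. The symbol $\sr$ denotes Bass's stable rank.

\begin{thmA}\label{t:ring}
The product $\prod_{\x\in\N^r}M_{b^{\x}\beta(\x)}(\F_q)$ has a subring $R$, containing the direct sum of the factors, such that:
\begin{enumerate}
\item each ideal of finite index in $R$ contains the kernel of the projection to a finite subproduct;
\item for each $\mathbf k$ there is an idempotent in $R$ whose components have ranks $b^{\x}\beta_{\mathbf k}(\x)$, and for each $t\in\N$ the central idempotent supported on $\{\x\mid x_1=t\}$ lies in $R$;
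\item $R$ is a finitely presented ring;
\item $\sr(R)<\infty$;
\item $K_2(R)=0$.
\end{enumerate}
\end{thmA}

Without residual finiteness there is far more freedom. Call a function $f$ on the positive integers \emph{quickly countable} if some deterministic multitape Turing machine, given $k$ in binary and a binary word $u$ of length at most $\sqrt k$, halts in $O(\sqrt k)$ steps, and accepts exactly $f(k)$ words $u$ for each $k$. The indicator function of any set that is decidable in polynomial time, such as the set of twin primes, is quickly countable.

\begin{thmA}\label{t:prescribe}
If $f$ is quickly countable, then $\prod_{k\ge1}\SL_{4k}(2)^{f(k)}$ is the profinite completion of a finitely presented group with property {\rm(T)}.
\end{thmA}

\begin{corA}\label{c:NP}
A set $X$ of positive integers, written in unary, belongs to {\rm NP} if and only if there are an integer $c\ge1$ and a finitely presented group whose finite simple quotients are exactly the groups $\SL_{4n^c}(2)$ with $n\in X$.
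\end{corA}

Finitely generated groups with prescribed simple sections or quotients were constructed by Segal \cite{Seg}, Pyber \cite{Pyb}, Kassabov and Nikolov \cite{KN}, and Kionke and Schesler \cite{KS}. These constructions do not provide finite presentations. For finitely presented groups, Bridson, Evans, Liebeck and Segal \cite{BELS} studied the families of simple quotients that can be detected by an algorithm.

The use of elementary matrices over a subring of a product of matrix algebras is taken from \cite{KN}. The ring used there has a Laurent polynomial ring as a quotient, and the resulting unwanted factor of the completion is removed by a further construction. Steinberg groups have recently been used by OpenAI \cite{OAI1} to produce a finitely presented, residually finite, infinite $2$-group, and by Khanh \cite{Kha} to present the unit group of a Leavitt algebra. The ring in Theorem \ref{t:ring} is the degree-zero part of a tensor product of Cohn algebras. It is finitely presented for much the same reason as Stallings's subgroup of a product of three free groups \cite{Sta}. Our bound on its stable rank adapts the marker arguments of symbolic dynamics. The proof of Theorem \ref{t:prescribe} borrows a device of Higman \cite{Hig} for controlling orders, and the method of Baumslag \cite{Bau} and Kharlampovich \cite{Kh} for deriving infinitely many commutation relations from finitely many.

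\section{Reducing Theorems \ref{t:main} and \ref{t:common} to Theorem \ref{t:ring}}

Rings are associative and unital. One writes $\sr(R)\le N$ if, whenever a column $(a_0,a_1,\dots,a_N)$ over $R$ is left invertible, there exist $\lambda_i\in R$ such that the column $(a_i+\lambda_ia_0)_{i=1}^N$ is left invertible.

\subsection{Steinberg groups}

For $n\ge3$, the group $\St_n(R)$ has generators $x_{ij}(a)$, where $1\le i\ne j\le n$ and $a\in R$. Its relations say that $x_{ij}$ is additive, that $[x_{ij}(a),x_{jk}(a')]=x_{ik}(aa')$ if $i\ne k$, and that $x_{ij}(a)$ commutes with $x_{kl}(a')$ if $j\ne k$ and $i\ne l$. It maps onto the group $E_n(R)<\GL_n(R)$ generated by the elementary matrices.

\begin{theorem}\label{t:St}
Let $R$ be a ring and let $n\ge4$.
\begin{enumerate}
\item {\rm\cite[Theorem 3]{KM}} If $R$ is finitely presented, then so is $\St_n(R)$.
\item {\rm\cite{EJ}} If $R$ is finitely generated, then $\St_n(R)$ has property {\rm(T)}.
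\item {\rm\cite{vdK,ST}} If $n\ge\sr(R)+2$, then the kernel of $\St_n(R)\to E_n(R)$ is isomorphic to $K_2(R)$.
\end{enumerate}
\end{theorem}

Given a homomorphism $R\to\prod_\alpha M_{k_\alpha}(\F_q)$, we say that the product is the \emph{completion} of $R$ if $R$ maps onto each finite subproduct and every ideal of finite index contains the kernel of one of these maps.

\begin{lemma}\label{l:csp}
If $R$ has completion $\prod M_{k_\alpha}(\F_q)$ and $n\ge4$, then the natural map $\St_n(R)\to\prod\SL_{nk_\alpha}(q)$ induces an isomorphism on the profinite completion of $\St_n(R)$.
\end{lemma}

\begin{proof}
Let $\phi$ be a homomorphism from $\St_n(R)$ to a finite group. Each set $I_{ij}=\{a\mid\phi(x_{ij}(a))=1\}$ is an additive subgroup of finite index. For distinct $i,j,k$, the commutator relations give $I_{ij}R\subseteq I_{ik}$ and $RI_{jk}\subseteq I_{ik}$. So all of the $I_{ij}$ are equal to one ideal. It follows that $\phi$ factors through $\St_n(\bar R)$ for some finite subproduct $\bar R$. Now $\sr(\bar R)=1$, and $K_2(\bar R)=0$ because $K_2(\F_q)=0$. By Theorem \ref{t:St}(3), $\St_n(\bar R)=E_n(\bar R)$, which is the corresponding finite product of groups $\SL_{nk_\alpha}(q)$. Each such product is a quotient of $\St_n(R)$.
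\end{proof}

\subsection{Enlarging the factors}

\begin{lemma}\label{l:morita}
Let $\varepsilon_1=1,\varepsilon_2,\dots,\varepsilon_m$ be idempotents in $R$, let $\varepsilon$ be the diagonal matrix with these entries, and let $S=\varepsilon M_m(R)\varepsilon$.
\begin{enumerate}
\item If $R$ is finitely presented, then so is $S$.
\item $K_2(S)\cong K_2(R)$ and $\sr(S)\le\sr(R)$.
\item If $R$ has completion $\prod M_{k_\alpha}(\F_q)$, then $S$ has completion $\prod M_{k'_\alpha}(\F_q)$, where $k'_\alpha$ is the sum of the ranks of the $\varepsilon_i$ in the $\alpha$th factor.
\end{enumerate}
\end{lemma}

\begin{proof}
To present $S$, take orthogonal idempotents $f_1,\dots,f_m$ with sum $1$, a presentation of $R$ in the corner $f_1Sf_1$, and elements $u_i\in f_1Sf_i$ and $v_i\in f_iSf_1$ with $v_iu_i=f_i$ and $u_iv_i=\varepsilon_i$. This proves (1).

Since $Sf_1S=S$ and $f_1Sf_1=R$, the two rings are Morita equivalent, and the ideals of $S$ are the sets $\varepsilon M_m(I)\varepsilon$ with $I$ an ideal of $R$. This gives (3) and the assertion about $K_2$. Finally, the stable rank of a ring is at most that of any full corner \cite{AG}.
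\end{proof}

\subsection{Summary of the reduction}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Lemma \ref{l:morita} to the ring of Theorem \ref{t:ring}, using $m_{\mathbf k}$ copies of the idempotent associated to $\mathbf k$. We obtain a finitely presented ring $S$ with completion $\prod M_{b^{\x}F(\x)}(\F_q)$. Like $R$, it embeds in its completion and contains the direct sum of the factors.

Let $n\ge\max\{4,\sr(R)+2\}$. By Theorem \ref{t:St}, $\St_n(S)$ is finitely presented, has property (T), and is isomorphic to $E_n(S)$. The latter is a subgroup of $\prod\SL_{nb^{\x}F(\x)}(q)$ that contains each factor. Lemma \ref{l:csp} shows that it is a frame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:common}]
By Matiyasevich's theorem \cite{Mat}, there is a polynomial $D\in\Z[x_1,\dots,x_r]$ such that
\[
\{t\in\N\mid D(\x)=0\text{ for some }\x\in\N^r\text{ with }x_1=t\}
\]
is recursively enumerable but not recursive. Choose $d\ge5$ greater than the degree of $D$, let $b_1,\dots,b_r$ be distinct primes with product $M$, and let $q=2$.

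The $\beta_{\mathbf k}$ form a $\Z$-basis for the integer-valued polynomials of degree less than $d$ in each variable. So $D=P-P'$, where $P$ and $P'$ are non-negative integer combinations of the $\beta_{\mathbf k}$. The polynomials
\[
F=1+M(\beta+P)\quad\text{and}\quad F'=1+M(\beta+P')
\]
are admissible. Let $S$ and $S'$ be the associated rings, fix $n$ as in the previous proof, and put $\G=\St_n(S')$.

Let $z_t\in S$ be the central idempotent supported on $\{x_1=t\}$, and put $\G_t=\St_n(z_tS)$. The ring $z_tS$ is a direct factor of $S$, so the previous proof shows that $\G_t$ is a frame for the product of the groups $\SL_{nb^{\x}F(\x)}(2)$ with $x_1=t$. A presentation of $\G_t$ is obtained from a fixed presentation of $\St_n(S)$ by adding the relator $x_{12}(1-z_t)$. Section \ref{s:stacks} describes $z_t$ explicitly and gives a procedure for writing it in terms of the ring generators, so these presentations form a recursive sequence.

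The groups $\G_t$ and $\G$ share a non-trivial finite quotient if and only if they share a simple one. This happens if and only if $b^{\x}F(\x)=b^{\mathbf y}F'(\mathbf y)$ for some $\x$ and $\mathbf y$ with $x_1=t$. The values of $F$ and $F'$ are prime to $M$, so this equation is equivalent to $\x=\mathbf y$ and $D(\x)=0$.
\end{proof}

\section{Rings of stacks}\label{s:stacks}

We write $\F=\F_q$ throughout the proof of Theorem \ref{t:ring}.

\subsection{The main construction}

The elements of $\Sigma=\{1,\dots,r\}\times\{1,\dots,d\}$ will be called \emph{stacks}, and the subsets $\Sigma_c=\{c\}\times\{1,\dots,d\}$ will be called \emph{teams}. A \emph{configuration} $\omega$ assigns to each $\sigma\in\Sigma_c$ a word $\omega_\sigma$ in the alphabet $\{0,\dots,b_c-1\}$. The left-hand end of the word is the \emph{top} of the stack. Configurations form a monoid $\Omega$ under concatenation on each stack.

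The \emph{height} $\ell(\omega)\in\N^\Sigma$ is the vector of word lengths, and $|\omega|$ is the sum of these lengths. For $h\in\Z^\Sigma$, let $\|h\|\in\Z^r$ be the vector of sums over the teams, and put $\|\omega\|=\|\ell(\omega)\|$. The set $\Omega_{\x}=\{\omega\mid\|\omega\|=\x\}$ has $b^{\x}\beta(\x)$ elements. A \emph{letter} is a configuration $\alpha$ with $|\alpha|=1$.

Let $V$ be the $\F$-vector space with basis $\Omega$, and let $V_{\x}$ be the span of $\Omega_{\x}$. For $u\in\Omega$, let $s_u$ be the operator $\omega\mapsto u\omega$. Let $t_u$ be its transpose, which sends $u\omega$ to $\omega$ and kills the other configurations. For letters $\alpha$ and $\gamma$ we have:
\begin{equation}\label{e:cohn}
\begin{aligned}
&\text{on the same stack, }t_\alpha s_\gamma\text{ is }1\text{ if }\alpha=\gamma,\text{ and is }0\text{ otherwise};\\
&\text{on different stacks, }s_\alpha\text{ and }t_\alpha\text{ commute with }s_\gamma\text{ and }t_\gamma.
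\end{aligned}
\end{equation}
Therefore the operators $s_ut_v$ span an algebra $A$. They are linearly independent: apply a putative relation to a configuration $v$ that occurs in it with $|v|$ minimal. We define
\[
R={\rm span}\{s_ut_v\mid\|u\|=\|v\|\},\qquad B={\rm span}\{s_ut_v\mid\ell(u)=\ell(v)\}.
\]
These are subalgebras of $A$. The ring $R$ preserves each $V_{\x}$, and so it is a subring of $\prod\End(V_{\x})$.

Let $B_D\subset B$ be spanned by those $s_ut_v$ for which all coordinates of $\ell(u)=\ell(v)$ are at most $D$. For a single stack with alphabet of size $b$, this algebra is $\prod_{h=0}^DM_{b^h}(\F)$. The factors with $h<D$ act on the words of length $h$, and the last factor acts on the top $D$ symbols of all other words. Taking tensor products, we see that $B_D$ is a product of matrix algebras indexed by $h\in\{0,\dots,D\}^\Sigma$. The simple module for the factor indexed by $h$ is spanned by the configurations of height $h$.

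A set of configurations is \emph{local} if, for some $D$, membership depends only on the top $D$ symbols of each stack; a shorter stack is seen in full. The coordinate projection onto such a set lies in $B_D$. In particular, $B$ contains the projection $e$ onto the empty configuration. The operators $s_uet_v$ are matrix units, so $R$ contains $\bigoplus\End(V_{\x})$.

\begin{proposition}\label{p:finite}
The ring $R$ has properties {\rm(1)} and {\rm(2)} of Theorem \ref{t:ring}.
\end{proposition}

\begin{proof}
Let $I$ be an ideal of finite index, and choose $D$ so that $|M_{2^D}(\F)|>|R/I|$. If $h$ has a coordinate equal to $D$, then the corresponding factor of $B_D$ is a simple ring larger than $R/I$, so it lies in $I$. Hence $1-p\in I$, where $p$ is the projection onto the configurations whose stacks are all shorter than $D$. These configurations lie in finitely many $V_{\x}$. An element $a\in R$ that vanishes on those $V_{\x}$ satisfies $a=a(1-p)\in I$. This proves (1).

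For (2), use the projections onto two local sets. The first consists of the configurations in which, for each $c$, only the first $k_c+1$ stacks of $\Sigma_c$ may be non-empty. The second consists of those in which $\Sigma_1$ holds exactly $t$ symbols.
\end{proof}

\subsection{A finite presentation}

\begin{proposition}\label{p:fp}
The ring $R$ is finitely presented.
\end{proposition}

\begin{proof}
Since $\F$ is finite, it is enough to present $R$ as an $\F$-algebra. It is the tensor product of the algebras associated to the individual teams, so we may assume that $r=1$. For letters $\alpha$ and $\beta$, put $\theta_{\alpha\beta}=s_\alpha t_\beta$. We also fix a letter $o$.

These elements generate $R$. Indeed, let $R_0$ be the subalgebra that they generate. If $\gamma$ lies on a stack that carries neither $\alpha$ nor $\beta$, then for all letters $\lambda$ and $\mu$,
\[
s_\lambda\theta_{\alpha\beta}t_\mu=\theta_{\lambda\gamma}\,\theta_{\alpha\beta}\,\theta_{\gamma\mu}\in R_0.
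\]
By inserting $t_os_o=1$ between the factors of a product, we deduce that $s_\lambda R_0t_\mu\subseteq R_0$. By induction on $|u|$, the algebra $R_0$ contains every $s_ut_v$ with $|u|=|v|$.

The following relations are consequences of \eqref{e:cohn}.
\begin{enumerate}
\item[(R1)] If $\beta$ and $\gamma$ lie on the same stack, then $\theta_{\alpha\beta}\theta_{\gamma\delta}$ is $\theta_{\alpha\delta}$ when $\beta=\gamma$, and is $0$ otherwise.
\item[(R2)] If $\alpha,\beta,\gamma$ lie on three different stacks, then $\theta_{\alpha\beta}\theta_{\gamma\delta}=\theta_{\gamma\beta}\theta_{\alpha\delta}$.
\item[(R3)] If $\beta,\gamma,\delta$ lie on three different stacks, then $\theta_{\alpha\beta}\theta_{\gamma\delta}=\theta_{\alpha\delta}\theta_{\gamma\beta}$.
\item[(R4)] If neither $\alpha$ nor $\beta$ shares a stack with $\gamma$ or $\delta$, then $\theta_{\alpha\beta}$ and $\theta_{\gamma\delta}$ commute.
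\end{enumerate}
Let $R'$ be the algebra with this finite presentation. We shall show that the action of $R'$ on any module $M$ factors through $R'\to R$. Taking $M=R'$ will complete the proof.

Put $M'=\theta_{oo}M$, and define maps
\[
s_\alpha=\theta_{\alpha o}:M'\to M,\qquad t_\alpha=\theta_{o\alpha}:M\to M'.
\]
By (R1), we have $s_\alpha t_\beta=\theta_{\alpha\beta}$ on $M$, and the first line of \eqref{e:cohn} holds on $M'$. In particular, $s_\alpha$ is injective and $t_\alpha$ is surjective.

Define $\theta'_{\alpha\beta}=t_\gamma\theta_{\alpha\beta}s_\gamma\in\End(M')$, where $\gamma$ is a letter whose stack carries neither $\alpha$ nor $\beta$. The choice of $\gamma$ is immaterial. If $\gamma'$ is another choice, then $t_\gamma=t_{\gamma'}\theta_{\gamma'\gamma}$ and $\theta_{\gamma'\gamma}s_\gamma=s_{\gamma'}$, while $\theta_{\gamma'\gamma}$ commutes with $\theta_{\alpha\beta}$ by (R4). Using (R4) again,
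\[
s_\gamma\theta'_{\alpha\beta}=\theta_{\gamma\gamma}\theta_{\alpha\beta}s_\gamma=\theta_{\alpha\beta}s_\gamma.
\]
Each defining relation involves at most four stacks, and $d\ge5$. Taking $\gamma$ on a fifth stack and using the injectivity of $s_\gamma$, we see that the $\theta'_{\alpha\beta}$ satisfy that relation. Thus $M'$ is again an $R'$-module.

By iterating, we obtain $R'$-modules $M=M_0,M_1,M_2,\dots$ and maps $s_\alpha:M_{k+1}\to M_k$ and $t_\alpha:M_k\to M_{k+1}$. Let $\alpha,\beta,\gamma$ lie on three different stacks. In the next three calculations, the symbols $\theta$ refer to the action on $M_k$. On $M_{k+1}$, (R3) and (R1) give
\[
s_\alpha t_\beta=\theta_{o\gamma}\theta_{\alpha\beta}\theta_{\gamma o}=\theta_{o\beta}\theta_{\alpha\gamma}\theta_{\gamma o}=\theta_{o\beta}\theta_{\alpha o}=t_\beta s_\alpha .
\]
From this and (R2), we get an equality of maps $M_{k+1}\to M_k$,
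\[
s_\alpha s_\beta t_\gamma=s_\alpha t_\gamma s_\beta=\theta_{\alpha\gamma}\theta_{\beta o}=\theta_{\beta\gamma}\theta_{\alpha o}=s_\beta s_\alpha t_\gamma ,
\]
and so $s_\alpha s_\beta=s_\beta s_\alpha$. Similarly, (R3) gives an equality of maps $M_k\to M_{k+1}$,
\[
s_\gamma t_\alpha t_\beta=t_\alpha s_\gamma t_\beta=\theta_{o\alpha}\theta_{\gamma\beta}=\theta_{o\beta}\theta_{\gamma\alpha}=s_\gamma t_\beta t_\alpha ,
\]
and so $t_\alpha t_\beta=t_\beta t_\alpha$.

We have now verified all of the relations \eqref{e:cohn}, except that $t_\alpha s_\beta$ is not defined on $M_0$. Hence each basis element $s_ut_v$ of $R$ defines an operator on $M_0$. To rewrite a product of two basis elements, one moves each $t_\alpha$ to the right past the operators $s_\beta$. Every such move takes place on some $M_k$ with $k\ge1$, so the outcome is the same as in $R$. Thus $M_0$ is an $R$-module on which $s_\alpha t_\beta$ acts as $\theta_{\alpha\beta}$.
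\end{proof}

\section{Bounding the stable rank}

An element of $R$ has \emph{range at most $L$} if it is a linear combination of elements $s_ut_v$ with $|u|=|v|\le L$. We shall find disjoint families of configurations on which all such elements act as finite matrices. The essential point is that these families have density bounded below independently of $L$.

Let $g=|\Sigma|$, let $b_*=\max b_c$, and define
\[
K=3\cdot2^g,\qquad C=(8b_*g)^g,\qquad N=2^gCK.
\]

\subsection{Markers}

Fix $L\ge1$, and let $m$ be a much larger integer. Consider a stack $\sigma$ whose alphabet has size $b$. Let $\nu$ be the least integer with $b^\nu\ge2m$, and let $\mu$ be the word $0^{\nu-1}1$. Two occurrences of $\mu$ in a word cannot overlap. Let $Y_\sigma$ be the set of words that begin with $\mu$ and in which no other occurrence of $\mu$ starts among the first $m$ symbols. Then
\begin{equation}\label{e:sep}
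uy=u'y'\ \text{ with }\ y,y'\in Y_\sigma\ \text{ and }\ |u|,|u'|<m\quad\Longrightarrow\quad u=u'.
\end{equation}

\begin{lemma}\label{l:dense}
If $m$ is large enough, then for each $h\ge m/g$, the proportion of words of length $h$ that have the form $uy$, with $y\in Y_\sigma$ and $2L\le|u|<m/g$, is at least $1/(8bg)$.
\end{lemma}

\begin{proof}
Fix an integer $k$ with $2L\le k\le m/g-\nu$. For a uniformly random word of length $h$, the probability that deleting the top $k$ symbols leaves a word in $Y_\sigma$ is at least
\[
b^{-\nu}(1-mb^{-\nu})\ge\frac1{4bm}.
\]
By \eqref{e:sep}, these events are disjoint for different $k$. Since $\nu=O(\log m)$, there are at least $m/(2g)$ values of $k$ when $m$ is large.
\end{proof}

Fix such an $m$. For $I\subseteq\Sigma$, let $p_I$ be the projection onto the local set of configurations $z$ such that $z_\sigma\in Y_\sigma$ for $\sigma\in I$ and $z_\sigma$ is empty for $\sigma\notin I$. By \eqref{e:sep}, if $|u|,|v|<m$ then
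\begin{equation}\label{e:units}
p_It_us_vp_I=\begin{cases}p_I&\text{if }u=v,\\0&\text{otherwise.}\end{cases}
\end{equation}
Let $\mathcal X_I$ be the set of $\x\in\N^r$ with $\sum x_c<m$ and $x_c\ge2L\,|I\cap\Sigma_c|$ for all $c$. Define an idempotent
\[
e_I=\sum_{\x\in\mathcal X_I}\ \sum_{u\in\Omega_{\x}}s_up_It_u\ \in B.
\]

\begin{lemma}\label{l:full}
There are $y_{I,j},y'_{I,j}\in R$ such that $\sum_{I\subseteq\Sigma}\sum_{j=1}^Cy_{I,j}\,e_I\,y'_{I,j}=1$.
\end{lemma}

\begin{proof}
Given $h\in\N^\Sigma$, let $I=\{\sigma\mid h_\sigma\ge m/g\}$. Consider a configuration of height $h$ in which each stack in $I$ has the form described in Lemma \ref{l:dense}. It can be written as $uz$, with $p_Iz=z$ and $\|u\|\in\mathcal X_I$, so it is fixed by $e_I$. These configurations make up a proportion at least $1/C$ of those of height $h$.

Choose $D$ so that $B_D$ contains all of the $e_I$. We have shown that in each matrix factor of $B_D$, some $e_I$ has rank at least $1/C$ times the size of the matrices. The identity of that factor is therefore a sum of $C$ matrices of the form $ye_Iy'$. Now sum over the factors.
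\end{proof}

\subsection{Shortening columns}

\begin{lemma}\label{l:local}
Let $a$ be a column and $a'$ a row, each with $K$ entries in $R$ of range at most $L$. For each $I\subseteq\Sigma$ there are a row $\kappa$ and a column $\iota$ over $R$ such that
\[
\kappa a=0,\qquad a'\iota=0,\qquad\kappa\iota=e_I.
\]
\end{lemma}

\begin{proof}
Write $p=p_I$ and fix $\x\in\mathcal X_I$. Let $\Omega^\circ_{\x}$ consist of those $v\in\Omega_{\x}$ that have at least $L$ symbols on each stack in $I$. Put $x_c^\circ=x_c-L|I\cap\Sigma_c|$, and note that $x_c^\circ\ge x_c/2$. Then
\[
\frac{|\Omega^\circ_{\x}|}{|\Omega_{\x}|}=\prod_{c=1}^r\ \prod_{i=1}^{d-1}\frac{x_c^\circ+i}{x_c+i}\ge2^{-g}.
\]
Thus the set $J=\{1,\dots,K\}\times\Omega^\circ_{\x}$ has at least $3|\Omega_{\x}|$ elements.

Let $v\in\Omega^\circ_{\x}$ and let $z$ be a configuration fixed by $p$. An element of range at most $L$, when applied to $vz$, reads and changes only symbols of $v$. This is because $v$ has at least $L$ symbols on the stacks in $I$, while $z$ is empty on the other stacks. From this observation and its transpose we obtain matrices $\Phi:\F^{\Omega_{\x}}\to\F^J$ and $\Psi:\F^J\to\F^{\Omega_{\x}}$ such that, for all $(k,v)\in J$,
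\[
pt_va_k=\sum_{u\in\Omega_{\x}}\Phi_{(k,v),u}\,pt_u,\qquad a'_ks_vp=\sum_{u\in\Omega_{\x}}\Psi_{u,(k,v)}\,s_up.
\]
The kernel of $\Psi$ has dimension at least $2|\Omega_{\x}|$, so it contains a subspace of dimension $|\Omega_{\x}|$ that meets the image of $\Phi$ trivially. Hence there are matrices $G:\F^J\to\F^{\Omega_{\x}}$ and $H:\F^{\Omega_{\x}}\to\F^J$ with $G\Phi=0$, $\Psi H=0$ and $GH=1$. Put
\[
\kappa^{\x}_k=\sum_{u,v}G_{u,(k,v)}\,s_upt_v,\qquad\iota^{\x}_k=\sum_{u,v}H_{(k,v),u}\,s_vpt_u.
\]
These elements lie in $R$. They satisfy $\kappa^{\x}a=0$ and $a'\iota^{\x}=0$. By \eqref{e:units}, the product $\kappa^{\x}\iota^{\x}$ equals $\sum_{u\in\Omega_{\x}}s_upt_u$, and $\kappa^{\x}\iota^{\mathbf y}=0$ when $\x\ne\mathbf y$. We take $\kappa=\sum\kappa^{\x}$ and $\iota=\sum\iota^{\x}$, summing over $\mathcal X_I$.
\end{proof}

\begin{proposition}\label{p:sr}
$\sr(R)\le N$.
\end{proposition}

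\begin{proof}
Suppose that $a'a+a_0'a_0=1$, where $a$ is a column of length $N$, $a'$ is a row of length $N$, and $a_0,a_0'\in R$. Choose $L$ to bound the ranges of the entries of $a$ and $a'$, and carry out the constructions above.

Divide the $N$ coordinates into groups of size $K$, indexed by the pairs $(I,j)$ of Lemma \ref{l:full}. Apply Lemma \ref{l:local} to each group, and multiply the resulting row on the left by $y_{I,j}$ and the resulting column on the right by $y'_{I,j}$. Putting the groups together, we obtain a row $\kappa$ and a column $\iota$ with $\kappa a=0$, $a'\iota=0$ and $\kappa\iota=1$. Then
\[
(a'+\kappa)(a+\iota a_0'a_0)=a'a+a_0'a_0=1,
\]
so $a+\iota a_0'a_0$ is left invertible.
\end{proof}

\section{The vanishing of $K_2$}

We use the non-connective $K$-theory of additive categories, which is unchanged by idempotent completion. If a group $\Lambda$ acts on an additive category $\A$, then the crossed product $\A\rtimes\Lambda$ has the same objects as $\A$, and its morphisms from $P$ to $P'$ are $\bigoplus_{\lambda\in\Lambda}\Hom_\A(P,\lambda P')$. For the trivial action one writes $\A[\Lambda]$. An additive category is \emph{regular coherent} if each finitely presented module over it has a finite resolution by finitely generated projectives.

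\begin{theorem}\label{t:FJ}
Let $\Lambda$ be a finitely generated free abelian group acting on an additive category $\A$. If $\A[\Z^m]$ is regular coherent for all $m\ge0$, then there is a spectral sequence
\[
E^2_{ij}=H_i(\Lambda;K_j(\A))\ \Longrightarrow\ K_{i+j}(\A\rtimes\Lambda).
\]
\end{theorem}

This is a combination of known results. The group $\Lambda$ satisfies the Farrell--Jones conjecture with coefficients in additive categories \cite{BFL}. By the transitivity principle \cite{BFL}, the assembly map for $E\Lambda$ is therefore an isomorphism, provided that the same is true for each infinite cyclic subgroup of $\Lambda$. For such a subgroup, the only obstructions are the twisted Nil-groups of $\A$ \cite{LS}, and these vanish under the stated hypothesis \cite{BL}. The spectral sequence is the Atiyah--Hirzebruch sequence for the source of the assembly map.

Grade $A$ by $\Z^\Sigma$, giving $s_ut_v$ degree $\ell(u)-\ell(v)$, so that $A_0=B$. Put
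\[
\mathcal N=\{h\in\Z^\Sigma\mid\|h\|\in\N^r\},\qquad\Lambda=\{h\in\Z^\Sigma\mid\|h\|=0\}.
\]
Let $\A$ be the category of finite direct sums of objects $P_h$, where $h\in\mathcal N$ and $\Hom(P_h,P_{h'})=A_{h-h'}$. The group $\Lambda$ acts on $\A$ by translating the indices. Since $t_vs_v=1$, the object $P_{h+\ell(v)}$ is the retract of $P_h$ defined by the idempotent $s_vt_v$.

\begin{lemma}\label{l:cat}
\begin{enumerate}
\item $K_j(\A\rtimes\Lambda)\cong K_j(R)$ for all $j$.
\item $\A[\Z^m]$ is regular coherent for all $m$.
\item $K_j(\A)\cong\Z[\mathcal N]\otimes K_j(\F)$ as $\Lambda$-modules, for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The endomorphism ring of $P_0$ in $\A\rtimes\Lambda$ is $R$. Each $h\in\mathcal N$ has a $\Lambda$-translate in $\N^\Sigma$, so in this category every $P_h$ is a retract of $P_0$. This proves (1).

Let $P=P_{h_1}\oplus\dots\oplus P_{h_k}$. Choose $h\in\Z^\Sigma$ with $h\le h_i$ for all $i$, and choose configurations $v_i$ of height $h_i-h$. Then $\End_\A(P)\cong\varepsilon M_k(B)\varepsilon$, where $\varepsilon$ is the diagonal matrix with entries $s_{v_i}t_{v_i}$. This ring is the increasing union of the rings $\varepsilon M_k(B_D)\varepsilon$, and each of those is a finite product of matrix algebras over $\F$.

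It follows that every morphism of $\A[\Z^m]$ is defined over a ring $S[\Z^m]$, where $S$ is a finite semisimple subring of some $\End_\A(P)$. The ring $S[\Z^m]$ is Noetherian of finite global dimension. Induction from $S[\Z^m]$ to $\A[\Z^m]$ is exact, because every $S$-module is projective. So the cokernel of the given morphism has a finite resolution by finitely generated projectives, which proves (2).

Since $K$-theory commutes with directed unions, the same description shows that the product map $K_0(\A)\otimes K_j(\F)\to K_j(\A)$ is an isomorphism. It also shows that $K_0(\A)$ is generated by the classes of the minimal idempotents of the rings $B_D\subset\End(P_h)$. Such an idempotent is equivalent to one of the form
\[
s_u\prod_{\sigma\in J}\Bigl(1-\sum_{\alpha\text{ on }\sigma}s_\alpha t_\alpha\Bigr)\,t_u,\qquad J\subseteq\Sigma .
\]
By inclusion--exclusion, its class is an integer combination of classes $[P_{h'}]$ with $h'\ge h$. Thus the $[P_h]$ generate $K_0(\A)$.

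For each $h'$ there is an additive functor that sends $P_h$ to the span of the configurations of height $h'-h$. This space has dimension one if $h=h'$, and is zero unless $h\le h'$. Taking $h'$ minimal among the indices in a putative relation, we see that the $[P_h]$ are linearly independent. This proves (3).
\end{proof}

\begin{proposition}\label{p:K2}
$K_2(R)=0$.
\end{proposition}

\begin{proof}
The group $\Lambda$ acts freely on $\mathcal N$. By Lemma \ref{l:cat}(3), the spectral sequence of Theorem \ref{t:FJ} is concentrated on the line $i=0$. Hence $K_2(R)\cong\Z[\mathcal N/\Lambda]\otimes K_2(\F)=0$.
\end{proof}

Propositions \ref{p:finite}, \ref{p:fp}, \ref{p:sr} and \ref{p:K2} together prove Theorem \ref{t:ring}. \qed

\section{Proving Theorem \ref{t:prescribe} with tori of odd size}

In this section all algebras are over $\F_2$. We describe a finitely presented algebra in three stages, determining its finite modules at each stage.

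\subsection{Tori}

Let $T_0$ be generated by units $\xi,\eta,\tau$ and elements $c,\rho,\delta,\pi,\pi'$, subject to the following relations.
\begin{enumerate}
\item[(T1)] $\xi\eta=\eta\xi$, \ $\tau\xi\tau^{-1}=\xi^2$, \ $\tau\eta\tau^{-1}=\eta^2$.
\item[(T2)] $c,\rho,\delta$ are commuting idempotents, with $c\rho=c\delta=\rho\delta$ and $\tau c\rho=c\rho$.
\item[(T3)] $c$ commutes with $\eta$, \ $\rho$ commutes with $\xi$, \ $\delta$ commutes with $\xi\eta$.
\item[(T4)] $\eta\pi\eta^{-1}+\pi=1+\rho$, \ $\xi\pi'\xi^{-1}+\pi'=1+c$, \ $\pi\rho=\pi'c=0$.
\end{enumerate}
For each odd $N$ there is a $T_0$-module $U_N$ with basis $\{(i,j)\mid0\le i,j<N\}$. The operators $\xi$ and $\eta$ add $1$ to $i$ and $j$ respectively, and $\tau$ doubles both coordinates, all modulo $N$. The idempotents $c$, $\rho$ and $\delta$ project onto the column $i=0$, the row $j=0$ and the diagonal $i=j$. Finally, $\pi$ and $\pi'$ multiply $(i,j)$ by $j$ and $i$ respectively.

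\begin{lemma}\label{l:torus}
Every finite $T_0$-module is a direct sum of modules $U_N$.
\end{lemma}

\begin{proof}
Let $M$ be a finite module. The operators $\xi$ and $\eta$ are conjugate to their squares, so $\xi^m=\eta^m=1$ on $M$ for some odd $m$. For $i,j,l\in\Z/m$, put
\[
c_i=\xi^ic\,\xi^{-i},\qquad\rho_j=\eta^j\rho\,\eta^{-j},\qquad\delta_l=\xi^l\delta\,\xi^{-l}.
\]
Conjugating (T2) by $\xi^i\eta^j$, we see that idempotents from different families commute, and that
\begin{equation}\label{e:lines}
c_i\rho_j=c_i\delta_{i-j}=\rho_j\delta_{i-j}.
\end{equation}
Summing the $m$ conjugates of each of the first two relations in (T4) gives $\sum\rho_j=\sum c_i=1$, because $m$ is odd.

By \eqref{e:lines}, $c_i\rho_j$ commutes with $c_{i'}$. Summing over $j$, we deduce that $c_i$ commutes with $c_{i'}$. In the same way, the $\rho_j$ commute with each other, and so do the $\delta_l$.

On a non-zero simultaneous eigenspace, let $X,Y,Z\subseteq\Z/m$ be the sets of indices for which $c_i$, $\rho_j$ and $\delta_l$, respectively, act as $1$. The sets $X$ and $Y$ are non-empty, and \eqref{e:lines} gives $X-Y\subseteq Z$, \ $Y+Z\subseteq X$ and $X-Z\subseteq Y$. Hence $X$, $Y$ and $Z=X-Y$ are cosets of a single subgroup, of index $N$ say. So $M=\bigoplus M(N;i,j)$, where $N$ divides $m$ and $i,j\in\Z/N$, and the operators $\xi$ and $\eta$ translate the indices.

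The image of $c\rho$ is $\bigoplus_NM(N;0,0)$, and $\tau$ acts trivially on it. For $v\in M(N;0,0)$ we therefore have
\[
\xi^Nv=\tau\xi^Nv=\xi^{2N}\tau v=\xi^{2N}v,
\]
so $\xi^Nv=v$. Similarly $\eta^Nv=v$. Thus $M=\bigoplus_NU_N\otimes M(N;0,0)$ as far as $\xi,\eta,\tau,c,\rho,\delta$ are concerned. Finally, $\pi$ vanishes on row $0$, and (T4) determines it on each row from its values on the previous row. So $\pi$ acts as it does on the $U_N$, and the same holds for $\pi'$.
\end{proof}

\subsection{Words}

Given a finite alphabet $\Theta$, form $T_1$ by adjoining two families $(a_s)_{s\in\Theta}$ and $(a'_s)_{s\in\Theta}$, each consisting of orthogonal idempotents with sum $1$. We require that:
\begin{itemize}
\item $a_s$ commutes with $\eta$, $\rho$, $\delta$ and every $a'_{s'}$;
\item $a'_s$ commutes with $\xi$, $c$ and $\delta$;
\item $a_s\delta=a'_s\delta$.
\end{itemize}
For a word $w=w_0\cdots w_{N-1}$ of odd length, we extend $U_N$ to a $T_1$-module $U_w$. Here $a_s$ projects onto the columns $i$ with $w_i=s$, and $a'_s$ projects onto the rows $j$ with $w_j=s$.

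\begin{lemma}\label{l:words}
Every finite $T_1$-module is a direct sum of modules $U_w$. These modules are absolutely simple and pairwise non-isomorphic.
\end{lemma}

\begin{proof}
We keep the notation of the previous proof. Conjugating by powers of $\eta$, we see that $a_s$ commutes with every $\rho_j$ and $\delta_l$. It therefore commutes with $c_i\rho_j$, and hence with $c_i$. So $a_s$ preserves each $M(N;i,j)$. As it commutes with $\eta$, it acts there by an operator $a_{s,i}\in\End(M(N;0,0))$ that does not depend on $j$. Likewise, $a'_s$ acts by an operator $a'_{s,j}$.

The relation $a_s\delta=a'_s\delta$ says that $a_{s,i}=a'_{s,i}$. Since $a_s$ commutes with $a'_{s'}$, all of the idempotents $a_{s,i}$ commute. Their simultaneous eigenspaces are indexed by the words of length $N$, and this proves the first assertion.

On $U_w$, the idempotent $c\rho$ has rank one, and multiplying it on each side by powers of $\xi$ and $\eta$ gives every matrix unit. The word $w$ can be read from the action of the $a_s$ on the images of $\xi^ic\rho$.
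\end{proof}

\subsection{Computations}

A \emph{local rule} has a finite set of states, some of which are accepting. Given $w\in\Theta^N$, it assigns a state to each cell $(i,j)$, with $0\le i,j<N$, as a fixed function of the following data:
\begin{itemize}
\item the symbol $w_i$, and whether $i=0$ and whether $j=0$;
\item the state in $(i-1,j)$, if $i>0$;
\item the states in $(i+e\bmod N,\,j-1)$ for $e$ in a fixed finite set, if $j>0$.
\end{itemize}
It \emph{accepts} $w$ if the state in $(0,N-1)$ is accepting.

\begin{lemma}\label{l:rule}
Let $\mathcal L\subset\Theta^*$ be a set of words of length at least $2$ that is decided in linear time by a deterministic multitape Turing machine. Then some local rule accepts exactly the words in $\mathcal L$.
\end{lemma}

\begin{proof}
Replace each work tape by two pushdown stores, and put the input in a further store that is only popped. Choose a constant $C_1$ so that, on inputs of length $N$, no store ever holds more than $C_1N$ symbols. Each row of cells will record a configuration of the machine. Cell $i$ holds the $i$th block of $C_1$ symbols from the top of each store, and cell $0$ also holds the control state and a flag that identifies it. In row $0$, the $i$th block of the input store consists of $w_i$ and $C_1-1$ blanks. We modify the machine to skip these blanks, which keeps the running time linear.

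Each new row advances the machine by $C_2$ steps, where $C_2(N-1)$ exceeds the running time for all $N\ge2$. These steps alter a bounded number of symbols at the top of each store and shift the remaining symbols by a bounded amount. Cell $0$ computes the new top symbols and the shifts from the previous row, and this bounded amount of information is handed along the row. Each cell then finds its new blocks among boundedly many cells of the previous row, using the flag to detect the end of that row. The states used in row $0$ are declared non-accepting, so words of length $1$ are rejected.
\end{proof}

\begin{proposition}\label{p:language}
If $\mathcal L$ is as in Lemma \ref{l:rule} and its words have odd length, then $T_1$ maps to a finitely presented algebra $T$ with completion $\prod_{w\in\mathcal L}\End(U_w)$.
\end{proposition}

\begin{proof}
Adjoin to $T_1$ a generator $\zeta_p$ for each state $p$ of a local rule for $\mathcal L$. It is intended to act on $U_w$ as the projection onto the cells in state $p$. With this interpretation, $\xi\zeta_p\xi^{-1}$ tests the state in $(i-1,j)$, and $\xi^{-e}\eta\,\zeta_p\,\eta^{-1}\xi^{e}$ tests the state in $(i+e,j-1)$.

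For each $p$, impose the relation that $\zeta_p$ is a sum of monomials, one for each set of data to which the rule assigns the state $p$. The monomial is the product of the tests for the neighbouring states in the data, multiplied on the right by $a_s$, by $c$ or $1-c$, and by $\rho$ or $1-\rho$, as the data dictate.

The intended operators satisfy these relations. Conversely, take a finite module and decompose it over $T_1$ as a sum of copies of the $U_w$. Order the cells by row and then by column. When a monomial is applied to a basis vector, either its right-hand factors kill the vector, or it evaluates the $\zeta_p$ only on basis vectors at earlier cells. By induction, each $\zeta_p$ acts on each basis vector as intended.

Finally, impose the relation $\zeta_p\,c\,\eta^{-1}\rho\,\eta=0$ for each non-accepting $p$, and call the resulting algebra $T$. Its finite modules are the finite direct sums of the $U_w$ with $w\in\mathcal L$. By Lemma \ref{l:words}, $T$ maps onto each finite product of the $\End(U_w)$. Since a finite quotient of $T$ is itself a finite module, there are no other finite quotients.
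\end{proof}

\begin{proof}[Proof of Theorem \ref{t:prescribe}]
The factors with $k\le8$ form a finite group, which can be added as a direct factor at the end. For $k\ge9$, let $N$ be the largest odd integer with $N^2\le k$. Then $k-N^2\le7N$ and $\sqrt k\le2N$.

Encode a pair $(k,u)$ as a word $w(k,u)$ of length $N$ with two tracks. The first track is the lexicographically least sequence of digits from $\{0,\dots,7\}$ with sum $k-N^2$. The second track is $u$, padded with blanks and written two symbols at a time. Let $\mathcal L$ be the set of words $w(k,u)$ for which the machine defining $f$ accepts $(k,u)$. This language is decidable in linear time: one checks the format, computes $N$ and $k$ in binary, and runs the machine for $O(N)$ steps.

Let $T$ be the algebra given by Proposition \ref{p:language}. For $1\le l\le7$, let $\varepsilon_{l+1}=\rho\sum a_s$, where the sum is over the symbols $s$ whose digit is at least $l$. On $U_{w(k,u)}$, the ranks of the idempotents $1,\varepsilon_2,\dots,\varepsilon_8$ add up to $k$. Lemma \ref{l:morita} therefore provides a finitely presented ring $S$ with completion $\prod_{k\ge9}M_k(\F_2)^{f(k)}$. By Theorem \ref{t:St} and Lemma \ref{l:csp}, the group $\St_4(S)$ has the required properties.
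\end{proof}

\begin{proof}[Proof of Corollary \ref{c:NP}]
Suppose that membership of $n$ in $X$ is certified by witnesses of length at most $n^a$ that can be checked in time $O(n^a)$. Let $f(k)$ be the number of witnesses for $n$ if $k=n^{2a}$, and let $f(k)=0$ if $k$ is not of this form. Then $f$ is quickly countable, and Theorem \ref{t:prescribe} supplies the group.

Conversely, fix a finite presentation. To certify that the group maps onto $\SL_{4n^c}(2)$, give matrices that satisfy the relations, together with straight-line programs that produce the elementary matrices from them. By the reachability lemma of Babai and Szemer\'edi \cite{BS}, these programs can be taken to have length polynomial in $n$.
\end{proof}

\begin{remarks}
(1) The groups in Theorem \ref{t:prescribe} are not claimed to be residually finite. We do not know which quickly countable functions can be realised by finitely presented frames. We also leave open whether the isomorphism problem for profinite completions is decidable among finitely presented frames.

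(2) OpenAI \cite{OAI2} have announced a hyperbolic group that is not residually finite. Granting this, there is a non-elementary hyperbolic group with no non-trivial finite quotients \cite{KW}. By \cite{BO}, every finitely presented group is then the quotient of a hyperbolic group by a normal subgroup that has no non-trivial finite quotients. So every product in Theorem \ref{t:prescribe} is also the profinite completion of a hyperbolic group. None of the results above depends on this remark.
\end{remarks}

\end{document}
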